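\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[unicode=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}
\title[Garsia-Rodemich spaces in high dimensions]{Garsia-Rodemich spaces: Dimension-free estimates and the John-Nirenberg inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Astashkin and Milman described the Garsia-Rodemich space $GaRo_X$ on a cube of $\mathbb{R}^n$ by means of the local maximal operator $M_s^{\#}$, with a range of $s$ and with constants that depend on $n$. We show that, for all $0<s<1/2$ and all rearrangement invariant spaces $X$,
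\[
\|f\|_{GaRo_X}\le C_s\|M_s^{\#}f\|_X ,
\]
where $C_s$ depends on $s$ alone. The range is best possible: at $s=1/2$ the inequality holds in each dimension, but its best constant tends to infinity with $n$. As applications, we prove the John-Nirenberg inequality for cubes, and the boundedness of the decreasing rearrangement on $BMO$, with constants independent of the dimension. The main tool is an almost orthogonality estimate for the partitions of a cube into $p^n$ equal cubes, $p$ prime.
\end{abstract}
\maketitle

\section{Introduction}

Let $Q_0=[0,1]^n$. For a real function $f\in L^1(Q_0)$ and a cube\footnote{Cubes have sides parallel to the coordinate axes.} $Q\subset Q_0$, let $f_Q$ be the mean of $f$ on $Q$, and let $\|f\|_{BMO}=\sup_Q\frac1{|Q|}\int_Q|f-f_Q|$. John and Nirenberg \cite{jn} proved that
\begin{equation}
|\{x\in Q:|f(x)-f_Q|>\lambda\}|\le c_1|Q|\exp\big(-c_2\lambda/\|f\|_{BMO}\big),\quad\lambda>0. \label{JN}
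\end{equation}
The usual proof gives a constant $c_2$ that is exponentially small in $n$. Wik \cite{wik} obtained $c_2$ of order $n^{-1/2}$, and Burchard-Dafni-Gibara \cite{bdg} obtained the corresponding bound $O(\sqrt n)$ for the decreasing rearrangement on $BMO$. To our knowledge these are the best estimates available. The problem of removing the dimension from (\ref{JN}) was studied by Cwikel-Sagher-Shvartsman \cite{css} (cf. also \cite{cw}, and \cite{sz} for norms defined by semigroups).

This problem is contained in a question about Garsia-Rodemich spaces. Let $\Gamma_f$ be the set of all $\gamma\in L^1(Q_0)$ such that\footnote{In \cite{mi}, \cite{am} the condition is summed over packings of cubes, which gives the same class.}
\[
\frac1{|Q|}\int_Q\int_Q|f(x)-f(y)|\,dx\,dy\le\int_Q\gamma\quad\text{for all cubes }Q\subset Q_0 .
\]
Given a rearrangement invariant (r.i.) space $X$, Milman \cite{mi} defined $GaRo_X$ by the finiteness of
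\[
\|f\|_{GaRo_X}=\inf\{\|\gamma\|_X:\gamma\in\Gamma_f\}.
\]
In particular, $\|f\|_{BMO}\le\|f\|_{GaRo_{L^\infty}}\le2\|f\|_{BMO}$. The local maximal operator of Str\"omberg and Jawerth-Torchinsky (cf. \cite{str}, \cite{jt}) is
\[
M_s^{\#}f(x)=\sup_{x\in Q\subset Q_0}\omega_s(f,Q),
\]
where
\[
\omega_s(f,Q)=\inf_{c\in\mathbb{R}}\inf\{\alpha\ge0:|\{y\in Q:|f(y)-c|>\alpha\}|<s|Q|\}.
\]
The main theorem of Astashkin-Milman \cite[Theorem 1]{am} provides $s_0(n)>0$ such that, for $0<s<s_0(n)$ and every r.i. space $X$,
\begin{equation}
c(n,s)\|M_s^{\#}f\|_X\le\|f\|_{GaRo_X}\le C(n,s)\|M_s^{\#}f\|_X. \label{AM}
\end{equation}
The second inequality, which rests on a lemma of Lerner \cite{ler}, is the self-improving one: it recovers mean oscillations from information that ignores a fixed proportion of each cube. If dependence on $n$ is allowed, then the range of $s$ can be enlarged by known methods. Str\"omberg \cite{str} reached $s=1/2$ for $X=L^\infty$, and the sparse bound of Pasquariello and Uriarte-Tuero \cite[Theorem 1.1]{pu} yields all $s<1/2$ for every $X$ (cf. also \cite{pt}). For $s>1/2$ the inequality is false, since $M_s^{\#}$ vanishes on characteristic functions.

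We determine exactly when this inequality is dimension-free. In Theorem \ref{main} below we show that
\begin{equation}
\|f\|_{GaRo_X}\le e^{C(1-2s)^{-2}}\|M_s^{\#}f\|_X,\quad 0<s<1/2, \label{new}
\end{equation}
with an absolute\footnote{In contrast with \cite{am}, an absolute constant does not depend on $n$. We write $F\preceq G$ if $F\le CG$ with $C$ absolute.} constant $C$. At $s=1/2$ the equivalence (\ref{AM}) still holds, but for every $X$ the best constant $C(n,1/2)$ tends to infinity with $n$ (cf. Theorem \ref{end}). The constant $c(n,s)$ must in general depend on $n$ (cf. Remark \ref{lower}). The argument behind (\ref{new}) also gives (\ref{JN}) with absolute constants $c_1,c_2$, as well as
\[
\|f^*\|_{BMO(0,1)}\preceq\|f\|_{BMO}
\]
(cf. Corollary \ref{cor}). The latter answers, for functions on a cube, a question raised in \cite{bdg}.

The idea of reducing (\ref{JN}) to a geometric statement about subsets of a cube comes from \cite{css}. Our statement is Theorem \ref{geo}.\footnote{Question A of \cite{css} requires a constant below a specific threshold. We do not answer it in that form.} The difficulty in proving it is that, in high dimensions, most points of $Q_0$ are very close to the boundary, so one cannot average over translates of a grid while staying inside $Q_0$. We average instead over the grids of mesh $1/p$, with $p$ prime. In Section \ref{sec:grid} we show that they suppress high frequencies almost as translated grids would. This allows us to compare them with a semigroup by square functions, as in Bourgain \cite{bo}. In Section \ref{sec:geo} we combine the comparison with the duality argument used by Ledoux \cite{led} for Buser's inequality.

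Section \ref{sec:back} collects the notation and the classical results that we use.

\section{Background Information\label{sec:back}}

\subsection{Rearrangement invariant spaces}
We follow the conventions of \cite{am} and \cite{bs}. The decreasing rearrangement is $f^*(t)=\inf\{\lambda\ge0:|\{|f|>\lambda\}|\le t\}$, $t>0$. A r.i. space $X$ is identified with its representation on $(0,1)$, so the same $X$ can be considered in all dimensions. We normalize $\|1\|_X=1$, so that $\|f\|_{L^1}\le\|f\|_X\le\|f\|_{L^\infty}$. If $h_X(\tau)$ is the norm of the dilation $F\mapsto F(\cdot/\tau)$ on $X$, then the \textbf{lower Boyd index} is $\alpha_X=\lim_{\tau\to0}\log h_X(\tau)/\log\tau$.

\subsection{Grids and multipliers}
Let $\mathbb{T}=\mathbb{R}/2\mathbb{Z}$. We give $\mathbb{T}^n$ its normalized measure, and write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb{T}^n)$. A function is called \textbf{even} if it is even in each variable. Functions on $Q_0$ are identified with their even extensions, which have the same distribution.

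Write $u=\sum_{\xi\in\mathbb{Z}^n}\hat u(\xi)e^{i\pi\xi\cdot x}$, and let $\Pi_L$ be the projection onto the frequencies of Euclidean length $|\xi|\le L$. Stein's maximal theorem \cite[Chapter III]{st} says that the maximal operator of a symmetric diffusion semigroup is bounded on $L^2$ with an absolute constant. Apply it to the multipliers $e^{-t|\xi|^2}$. Since $\sum_j|\chi_{\{|\xi|\le2^j\}}-e^{-4^{-j}|\xi|^2}|^2\preceq1$, we get
\begin{equation}
\big\|\sup_{j\ge0}|\Pi_{2^j}u|\big\|\preceq\|u\|. \label{max}
\end{equation}

For $k\in\mathbb{N}$, cutting each coordinate at the points of $k^{-1}\mathbb{Z}$ divides $\mathbb{T}^n$ into \textbf{cells} of side $1/k$. Let $\cE_k$ be the corresponding conditional expectation. The Poincar\'e inequality on the cells gives
\begin{equation}
\|u-\cE_ku\|^2\le k^{-2}\sum_\xi|\xi|^2|\hat u(\xi)|^2. \label{poin}
\end{equation}
Let $\cE_{k,y}$ be the conditional expectation for the grid translated by $y$, and let $S_k=\int_{\mathbb{T}^n}\cE_{k,y}\,dy$. In each coordinate $S_k$ is the convolution with the law of $(\theta-\theta')/k$, where $\theta,\theta'$ are independent and uniform on $[0,1]$. Its symbol is $\sigma_k(\xi)=\prod_i(\sin t_i/t_i)^2$, with $t_i=\pi\xi_i/(2k)$. From $\sin t/t\ge1-t^2/6$ and $(\sin t/t)^2\le(1+t^2/3)^{-1}$ we obtain
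\begin{equation}
\sigma_k(\xi)\ge\tfrac14\ \text{ if }|\xi|\le k,\qquad 1-\sigma_k(\xi)\ge\tfrac13\min(1,|\xi|^2/k^2)\ \text{ for all }\xi. \label{sigma}
\end{equation}

\subsection{The lattice heat semigroup}
Let $e$ run over the $2n$ vectors $\pm e_i/k$, and put
\begin{gather*}
\delta_eu=u(\cdot+e)-u,\qquad|\nabla_ku|^2=\sum_e|\delta_eu|^2,\\
\cL_{k,i}=-\delta_{e_i/k}-\delta_{-e_i/k},\qquad\cL_k=\sum_i\cL_{k,i},\qquad H_t^k=e^{-t\cL_k}.
\end{gather*}
Then $\langle\cL_ku,w\rangle=\frac12\sum_e\langle\delta_eu,\delta_ew\rangle$, and $H_t^k$ is the convolution with a symmetric probability measure. All functions of $\cL_k$ commute with $\cE_k$. The symbol of $\cL_k$ satisfies
\begin{equation}
4|\xi|^2/k^2\le4\sum_i\sin^2\frac{\pi\xi_i}{2k}\le\pi^2|\xi|^2/k^2,\quad|\xi|\le k. \label{symb}
\end{equation}
For bounded real $h$, the derivative of $H^k_\tau\big((H^k_{t-\tau}h)^2\big)$ in $\tau$ is $H^k_\tau|\nabla_kH^k_{t-\tau}h|^2$. By Jensen's inequality this is at least $|\nabla_kH_t^kh|^2$. Integrating over $0<\tau<t$ gives the familiar pointwise bound
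\begin{equation}
t|\nabla_kH_t^kh|^2\le H_t^k(h^2). \label{rev}
\end{equation}

Let $w=\cE_kw$, and let $L\ge k$ be an integer. In one variable, the displacement $(\theta-\theta')/L$ takes a uniformly distributed point of a cell of length $1/k$ to the next cell on either side with probability $k/(6L)$. Hence
\[
\langle S_Lw,w\rangle=\Big\langle\prod_i\Big(1-\frac k{6L}\cL_{k,i}\Big)w,w\Big\rangle .
\]
The factors are multipliers with values in $[1/3,1]$. We use (\ref{sigma}), together with $\prod(1-a_i)\le e^{-\sum a_i}$ and, for $L=k$, with $1-\prod(1-a_i)\le\min(1,\sum a_i)$. This gives
\begin{align}
\|\Pi_Lw\|^2&\le4\langle H^k_{k/(6L)}w,w\rangle, \label{lat1}\\
\sum_\xi\min(1,|\xi|^2/k^2)|\hat w(\xi)|^2&\preceq\langle(1-H_1^k)w,w\rangle. \label{lat2}
\end{align}

\subsection{Primes}
For $K\ge2$, let $\cP(K)$ be the set of primes in $(K,2K]$. We write $\Av$ for the arithmetic mean. Let $\varphi$ be Euler's function and let $d$ be the divisor function. We use the elementary estimates $\#\cP(K)\succeq K/\log K$ and $q/\varphi(q)\le d(q)\preceq q^{1/8}$ (cf. \cite{hw}). We also use the \textbf{Brun-Titchmarsh inequality} \cite[Theorem 2]{mv}: an interval of positive numbers of length $Y>q$ contains at most $2Y/(\varphi(q)\log(Y/q))$ primes from a given reduced residue class modulo $q$.

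\section{A dimension-free estimate for the Garsia-Rodemich spaces}

Our main result is the following.

\begin{theorem}
\label{main}There is an absolute constant $C$ with the following property. Put $\kappa_s=e^{C(1-2s)^{-2}}$ for $0<s<1/2$, and $\kappa_{1/2}=2\cdot3^n$. Then, for all $0<s\le1/2$, all r.i. spaces $X$ and all $f\in L^1(Q_0)$,
\[
c(n,s)\|M_s^{\#}f\|_X\le\|f\|_{GaRo_X}\le8\kappa_s\|M_s^{\#}f\|_X ,
\]
where $c(n,s)>0$. More precisely, $8\kappa_sM_s^{\#}f\in\Gamma_f$ whenever $M_s^{\#}f$ is integrable.
\end{theorem}

We derive it from a geometric statement, which is proved in Section \ref{sec:geo}.

\begin{theorem}
\label{geo}Let $0<s\le1/2$, and let $E,G$ be measurable subsets of a cube $Q$. Suppose that every cube $W\subset Q$ satisfies
\begin{equation}
s|W|\le|E\cap W|\le(1-s)|W|\ \Longrightarrow\ |G\cap W|\ge|W|/2. \label{hyp}
\end{equation}
Then $\min(|E|,|Q\setminus E|)\le\kappa_s|G|$.
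\end{theorem}

The link between the two theorems is provided by

\begin{lemma}
\label{level}For $0<s\le1/2$, $\lambda\in\mathbb{R}$ and every cube $Q\subset Q_0$,
\[
\min\big(|Q\cap\{f>\lambda\}|,|Q\cap\{f\le\lambda\}|\big)\le\kappa_s\,|Q\cap\{|f-\lambda|\le2M_s^{\#}f\}|.
\]
\end{lemma}

\begin{proof}
We verify (\ref{hyp}) for $E=Q\cap\{f>\lambda\}$ and the set $G$ on the right. Suppose that $s|W|\le|E\cap W|\le(1-s)|W|$, and let $\alpha>\omega_s(f,W)$. For some $c$, the set $W\cap\{|f-c|\le\alpha\}$ has measure greater than $(1-s)|W|$. It therefore meets both $E$ and $W\setminus E$, whence $|c-\lambda|\le\alpha$. Thus $|f-\lambda|\le2\alpha$ on at least half of $W$. Let $\alpha\downarrow\omega_s(f,W)$, and recall that $\omega_s(f,W)\le M_s^{\#}f$ on $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{level} and Fubini's theorem,
\begin{align*}
\frac1{|Q|}\int_Q\int_Q|f(x)-f(y)|\,dx\,dy&=\frac2{|Q|}\int_{\mathbb{R}}|Q\cap\{f>\lambda\}|\,|Q\cap\{f\le\lambda\}|\,d\lambda\\
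&\le2\kappa_s\int_{\mathbb{R}}|Q\cap\{|f-\lambda|\le2M_s^{\#}f\}|\,d\lambda=8\kappa_s\int_QM_s^{\#}f .
\end{align*}
This gives the upper estimate. The lower one follows from (\ref{AM}), because $M_s^{\#}f$ decreases as $s$ increases.
\end{proof}

\begin{remark}
\label{lower}The lower estimate is not dimension-free for $X=L^p$, $p<\infty$. Let $f=\chi_E$ with $E=[0,1/2]^n$. Then $2f\in\Gamma_f$, while $M_s^{\#}f\ge1/2$ on each of the cubes $E+e_i/4$. Hence $\|M_s^{\#}f\|_{L^p}\ge\frac14(n/2)^{1/p}\|f\|_{GaRo_{L^p}}$.
\end{remark}

\section{Averages over grids of prime mesh\label{sec:grid}}

For integers $2\le K\le L$ we put $\rho=\max(K/L,K^{-1/4})$. We first show that a short interval is rarely cut by a prime grid.

\begin{lemma}
\label{primes}Let $I\subset\mathbb{R}$ be an interval of length $1/L$. The proportion of $p\in\cP(K)$ for which $I$ meets $p^{-1}\mathbb{Z}\setminus\mathbb{Z}$ is $\preceq\rho^{3/4}$.
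\end{lemma}

\begin{proof}
Fix $x\in I$. By Dirichlet's approximation theorem, $x=a/q+\beta$ with $(a,q)=1$, $1\le q\le K^{1/2}$ and $q|\beta|\le K^{-1/2}$. Suppose that $b/p\in I$ and $p\nmid b$, and let $h=bq-pa$. Since $p$ is a prime larger than $q$, we have $h\ne0$ and $(h,q)=1$. Moreover,
\[
|p\beta-h/q|=|px-b|\le2\rho,\qquad\text{so}\qquad|h|\le M:=2q(K|\beta|+\rho).
\]
Once $h$ is given, $p$ lies in a single reduced class modulo $q$, and in an interval of length $Y=\min(K,4\rho/|\beta|)$. Note that $Y/q\ge K^{1/4}$ and $MY\le10q\rho K$. By the Brun-Titchmarsh inequality, the proportion in question is
\[
\preceq\frac{Y}{K\varphi(q)}\,\#\{1\le h\le M:(h,q)=1\}.
\]
If $q\le1/\rho$, we bound the last factor by $M$, and the proportion is $\preceq\rho q/\varphi(q)\preceq\rho^{7/8}$. If $q>1/\rho$, we bound it by $M\varphi(q)/q+d(q)$, using inclusion-exclusion. The proportion is then $\preceq\rho+d(q)^2/q\preceq\rho^{3/4}$.
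\end{proof}

The next lemma transfers this one-dimensional fact to all dimensions without loss.

\begin{lemma}
\label{high}If $u\in L^2(\mathbb{T}^n)$ is even and $\Pi_Lu=0$, then
\[
\Av_{p\in\cP(K)}\|\cE_pu\|^2\preceq\rho^{3/4}\|u\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\cE_p'$ be the conditional expectation obtained by cutting each coordinate only at the points of $p^{-1}\mathbb{Z}\setminus\mathbb{Z}$. This merges the two arcs adjacent to $0$, and the two arcs adjacent to $1$. Since $u$ is even, $\cE_pu=\cE_p'u$.

We claim that, for any $y$ and any $w\in L^2(\mathbb{T}^n)$ with $\cE_{L,y}w=0$,
\begin{equation}
\Av_{p\in\cP(K)}\|\cE_p'w\|^2\preceq\rho^{3/4}\|w\|^2. \label{claim}
\end{equation}
In each coordinate the translated grid has $2L$ arcs. Choose an orthonormal basis of $L^2(\mathbb{T})$ formed by their normalized characteristic functions and by functions of mean zero, each supported in one arc. Expand $w=\sum c_\psi\psi$ in the tensor product basis. Every $\psi$ that occurs has a factor of mean zero. Select one, and let $I_\psi$ be its arc. If $I_\psi$ does not meet $p^{-1}\mathbb{Z}\setminus\mathbb{Z}$, then $\cE_p'\psi=0$. Since $\cE_p'$ is a contraction,
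\[
\|\cE_p'w\|^2\le\sum\big\{|c_\psi|^2:I_\psi\text{ meets }p^{-1}\mathbb{Z}\setminus\mathbb{Z}\big\},
\]
and (\ref{claim}) follows from Lemma \ref{primes}.

By (\ref{sigma}) we can write $u=(1-S_L)z=\int(1-\cE_{L,y})z\,dy$ with $\|z\|\le3\|u\|$. Apply (\ref{claim}) to $w=(1-\cE_{L,y})z$ and use Jensen's inequality.
\end{proof}

We now sum over scales. Fix $A\ge1$ and an integer $N$ with $2^{N/4}\ge2A$. Write
\[
\Theta(u)=\sum_\xi\min(1,4^{-N}|\xi|^2)|\hat u(\xi)|^2,\qquad{\sum}^*=\sum_{j\ge N}\ \Av_{p\in\cP(2^j)},
\]
and let $R^p_\lambda$ be the spectral projection of $\cL_p$ corresponding to $(\lambda,\infty)$.

\begin{lemma}
\label{square}For every even $u\in L^2(\mathbb{T}^n)$ we have

(i) $\sum^*\|\cE_pu-\Pi_{2^j}u\|^2\preceq\Theta(u)$;

(ii) $\sum^*\|R^p_\lambda\cE_pu\|^2\preceq\lambda^{-2/3}\Theta(u)$ for $1\le\lambda\le A$;

(iii) $\sum^*\|\nabla_p(1-R^p_A)\cE_pu\|^2\preceq A^{1/3}\Theta(u)$.
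\end{lemma}

\begin{proof}
Summing a geometric series, we have
\begin{equation}
\sum_{j\ge N}4^{-j}\sum_{|\xi|\le2^j}|\xi|^2|\hat u(\xi)|^2\preceq\Theta(u). \label{low}
\end{equation}
Let $0\le r\le N/4$ be an integer. Split $(1-\Pi_{2^{j+r}})u$ into the pieces $(\Pi_{2^{j+i+1}}-\Pi_{2^{j+i}})u$, $r\le i<j/4$, and a remainder. Lemma \ref{high} applies to the pieces with $\rho=2^{-i}$, and to the remainder with $\rho=2^{-j/4}$. For fixed $i$ the pieces are orthogonal as $j$ varies, and $\|(1-\Pi_{2^N})u\|^2\le\Theta(u)$. Hence, by Minkowski's inequality,
\begin{equation}
{\sum}^*\|\cE_p(1-\Pi_{2^{j+r}})u\|^2\preceq\Big(\Big(\sum_{i\ge r}2^{-3i/8}\Big)^2+\sum_{j\ge N}2^{-3j/16}\Big)\Theta(u)\preceq2^{-3r/4}\Theta(u). \label{tail}
\end{equation}

(i) Combine (\ref{tail}) for $r=0$ with (\ref{poin}) and (\ref{low}).

(ii) Choose $r$ with $\lambda^{8/9}<2^r\le2\lambda^{8/9}$, so that $1\le r\le N/4$. With $L=2^{j+r}\ge p$, write
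\[
u=\Pi_{2^j}u+(\Pi_L-\Pi_{2^j})u+(1-\Pi_L)u .
\]
Since $R^p_\lambda\le\cL_p/\lambda$, the first term contributes $\preceq\lambda^{-1}\Theta(u)$, by (\ref{symb}) and (\ref{low}). The third contributes $\preceq\lambda^{-2/3}\Theta(u)$, by (\ref{tail}). For the second, (\ref{lat1}) gives the operator norm bound
\[
\|R^p_\lambda\cE_p\Pi_L\|^2=\|\Pi_L\cE_pR^p_\lambda\|^2\le4e^{-\lambda p/(6L)}\le4e^{-\lambda^{1/9}/12}.
\]
Its contribution is therefore $\preceq re^{-\lambda^{1/9}/12}\Theta(u)\preceq\lambda^{-2/3}\Theta(u)$.

(iii) Let $v=\cE_pu$. By the spectral theorem,
\[
\tfrac12\|\nabla_p(1-R_A^p)v\|^2\le\langle\min(\cL_p,1)v,v\rangle+\int_1^A\|R^p_\lambda v\|^2d\lambda .
\]
The first term is at most $2\|\cL_p^{1/2}\Pi_{2^j}u\|^2+2\|\cE_p(1-\Pi_{2^j})u\|^2$, and we apply (\ref{symb}), (\ref{low}) and (\ref{tail}). To the integral we apply (ii).
\end{proof}

What matters below is that the product of the bounds $A^{-2/3}$ and $A^{1/3}$ tends to zero as $A\to\infty$.

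\section{Cubes of intermediate density\label{sec:geo}}

\begin{proof}[Proof of Theorem \ref{geo}]
We may assume that $Q=Q_0$ and, passing to the complement if necessary, that $0<|E|\le1/2$.

The case $s=1/2$ is elementary. For almost every $x\in E$, the density of $E$ in the cube $x+r(Q_0-x)$ is continuous in $r\in(0,1]$, tends to $1$ as $r\to0$, and is at most $1/2$ at $r=1$. So it equals $1/2$ for some $r$. By (\ref{hyp}), almost all of $E$ is covered by open cubes $W$ with $|W|\le2|G\cap W|$. Vitali's covering lemma gives $|E|\le2\cdot3^n|G|$.

From now on $\eta=1/2-s>0$. For a large absolute constant $C_1$, to be fixed at the end, let
\[
m=\lceil C_1\eta^{-2}\rceil,\qquad T=4^m,\qquad A=(C_1\eta^{-3}T^{3/2})^6,
\]
and let $N$ be the least integer with $2^{N/4}\ge2A$. Put $g=\chi_E$ and $\Theta=\Theta(g)$, so that $\Theta\ge4^{-N}|E|/2>0$. We shall derive a contradiction from the assumption
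\begin{equation}
(T|G||E|)^{1/2}\le A^{-2/3}\Theta. \label{contra}
\end{equation}
This suffices, since the negation of (\ref{contra}) gives $|E|\le4\cdot16^NTA^{4/3}|G|$, and the logarithm of this constant is $\preceq\eta^{-2}$.

\smallskip
\emph{Step 1: choice of the grids.} For each $j\ge N$ we choose a prime $p_j\in\cP(2^j)$, and write
\[
v_j=\cE_{p_j}g,\qquad F_j=(1-R_A^{p_j})v_j,\qquad w_j=\cE_{p_j}\chi_G,\qquad H_{j,t}=H_t^{p_j}.
\]
Given four nonnegative functions on $\cP(2^j)$, there is a prime at which each is at most five times its mean. By Lemma \ref{square} we can therefore arrange that
\begin{gather}
\sum_j\|v_j-\Pi_{2^j}g\|^2\preceq\Theta,\qquad\sum_j\|w_j-\Pi_{2^j}\chi_G\|^2\preceq|G|, \label{ch1}\\
\sum_j\|v_j-F_j\|^2\preceq A^{-2/3}\Theta,\qquad\sum_j\|\nabla_{p_j}F_j\|^2\preceq A^{1/3}\Theta. \label{ch2}
\end{gather}

We record two consequences of (\ref{ch1}). Since $(1-e^{-z})^2\le z$, (\ref{symb}) and (\ref{low}) give $\sum_j\|(1-H_{j,t})\Pi_{2^j}\chi_G\|^2\preceq t|G|$. Together with (\ref{max}), this yields
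\begin{equation}
\big\|\sup_jH_{j,t}w_j\big\|^2\preceq T|G|,\quad0\le t\le T. \label{maxG}
\end{equation}
Next, by (\ref{symb}) and $T=4^m$, the symbol of $H_{j+m,T}\Pi_{2^{j+m}}-\Pi_{2^j}$ is bounded in modulus by $\pi^24^{-j}|\xi|^2$ if $|\xi|\le2^j$, and by $e^{-4^{-j}|\xi|^2}$ otherwise. The sum of the squares of these bounds over $j\ge N$ is $\preceq\min(1,4^{-N}|\xi|^2)$. Hence $\sum_{j\ge N}\|H_{j+m,T}v_{j+m}-v_j\|^2\preceq\Theta$, with a constant independent of $m$. Consequently there is a progression $J=\{j_1,j_1+m,\dots\}$, with $N\le j_1<N+m$, such that
\begin{equation}
\sum_{j\in J}\|H_{j+m,T}v_{j+m}-v_j\|^2\preceq\Theta/m. \label{chain}
\end{equation}

\smallskip
\emph{Step 2: use of the hypothesis.} Let
\[
b_j=\chi_{\{v_j>1/2\}},\qquad D_j=\{w_j\ge1/4\}\cup\{|v_j-F_j|>\eta/2\}.
\]
Each cell is a reflected copy of a subcube of $Q_0$, so (\ref{hyp}) gives
\begin{equation}
|v_j-1/2|>\eta\quad\text{outside }D_j. \label{gap}
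\end{equation}
Moreover, for $e=\pm e_i/p_j$,
\begin{equation}
x,\,x+e\notin D_j\ \Longrightarrow\ b_j(x)=b_j(x+e). \label{edge}
\end{equation}
Indeed, otherwise the cells of $x$ and $x+e$ reflect onto two subcubes of $Q_0$ with a common face, in which the densities of $E$ lie on opposite sides of $1/2$. Sliding one onto the other, we find a cube $W$ of the same size, contained in their union, in which $E$ has density $1/2$. Then $|G\cap W|\ge|W|/2$, so $w_j\ge1/4$ on one of the two cells, a contradiction.

Call a sequence of real functions $(h_j)_{j\ge N}$ \emph{admissible} if $\sum_j|h_j|\le\chi_U$ for some set $U$ with $|U|\le3|E|$. For such a sequence and $0\le t\le T$, (\ref{maxG}), (\ref{contra}) and (\ref{ch2}) give
\begin{equation}
\sum_j\langle\chi_{D_j},H_{j,t}|h_j|\rangle\le4\int_U\sup_jH_{j,t}w_j+\frac4{\eta^2}\sum_j\|v_j-F_j\|^2\preceq\eta^{-2}A^{-2/3}\Theta. \label{small}
\end{equation}

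\smallskip
\emph{Step 3: the functions $b_j$ are almost invariant.} We claim that, for every admissible sequence,
\begin{equation}
\sum_j|\langle(1-H_{j,T})b_j,h_j\rangle|\preceq\eta^{-2}T^{1/2}A^{-1/6}\Theta. \label{inv}
\end{equation}
Let $\Psi$ be the continuous function equal to $0$ on $(-\infty,\frac{1-\eta}2]$, equal to $1$ on $[\frac{1+\eta}2,\infty)$, and linear in between. Put $\Phi_j=\Psi(F_j)$. By (\ref{gap}), $\Phi_j=b_j$ outside $D_j$. By (\ref{small}) with $t=0$ and $t=T$, it is therefore enough to prove (\ref{inv}) with $\Phi_j$ in place of $b_j$.

By (\ref{edge}), $\delta_e\Phi_j(x)=0$ unless $x$ or $x+e$ lies in $D_j$. Also $|\delta_e\Phi_j|\le\eta^{-1}|\delta_eF_j|$. Using the symmetry $(x,e)\mapsto(x+e,-e)$, and then the Cauchy-Schwarz inequality and (\ref{rev}), we obtain
\begin{align*}
|\langle(1-H_{j,T})\Phi_j,h_j\rangle|&=\Big|\int_0^T\frac12\sum_e\langle\delta_e\Phi_j,\delta_eH_{j,t}h_j\rangle\,dt\Big|\\
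&\le\frac1\eta\int_0^T\int_{D_j}|\nabla_{p_j}F_j|\,|\nabla_{p_j}H_{j,t}h_j|\,dx\,dt\\
&\le\frac1\eta\|\nabla_{p_j}F_j\|\int_0^T\langle\chi_{D_j},H_{j,t}|h_j|\rangle^{1/2}\frac{dt}{\sqrt t}.
\end{align*}
By (\ref{ch2}) and (\ref{small}), the sum over $j$ is
\[
\preceq\eta^{-1}(A^{1/3}\Theta)^{1/2}\,T^{1/2}\,(\eta^{-2}A^{-2/3}\Theta)^{1/2},
\]
which proves (\ref{inv}).

\smallskip
\emph{Step 4: conclusion.} Let $b=b_{j_1}$ and $U=\{g\ne b\}$. Since $b\le2v_{j_1}$, we have $\int b\le2|E|$ and $|U|\le3|E|$. By the Lebesgue differentiation theorem, $b_j\to g$ almost everywhere. Hence, up to a null set, $U$ is a disjoint union of sets $U_j$, $j\in J$, with $b_{j+m}\ne b_j$ on $U_j$.

Suppose that $x\in U_j\setminus D_j$ and $|H_{j+m,T}v_{j+m}(x)-v_j(x)|\le\eta/2$. If $b_j(x)=0$, then $b_{j+m}(x)=1$, while (\ref{gap}) gives
\[
H_{j+m,T}b_{j+m}(x)\le2H_{j+m,T}v_{j+m}(x)\le1-\eta .
\]
If $b_j(x)=1$ we argue in the same way with $1-b_{j+m}\le2(1-v_{j+m})$. In both cases $|(1-H_{j+m,T})b_{j+m}(x)|\ge\eta$. Thus
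\[
|U_j|\le|U_j\cap D_j|+\frac4{\eta^2}\|H_{j+m,T}v_{j+m}-v_j\|^2+\frac1\eta\int_{U_j}|(1-H_{j+m,T})b_{j+m}| .
\]
We sum over $j\in J$. For the first term we use (\ref{small}) with $t=0$ and $h_j=\chi_{U_j}$. For the second we use (\ref{chain}). For the third we use (\ref{inv}) with $h_{j+m}=\chi_{U_j}\sgn\big((1-H_{j+m,T})b_{j+m}\big)$. Unspecified terms of these sequences are zero. The result is
\[
|U|\preceq\big(\eta^{-2}m^{-1}+\eta^{-3}T^{1/2}A^{-1/6}\big)\Theta .
\]
On the other hand, $p_{j_1}^2\le4^NT$. Hence (\ref{lat2}), and (\ref{inv}) with the single term $h_{j_1}=b$, give
\[
\Theta(b)\preceq T\langle(1-H_{j_1,T})b,b\rangle\preceq\eta^{-2}T^{3/2}A^{-1/6}\Theta .
\]
Altogether,
\[
\Theta\le2\Theta(b)+2|U|\preceq\big(\eta^{-2}m^{-1}+\eta^{-3}T^{3/2}A^{-1/6}\big)\Theta\le2\Theta/C_1 .
\]
The implied constant does not depend on $C_1$, so this is a contradiction when $C_1$ is large enough.
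\end{proof}

\section{Rearrangement inequalities and the John-Nirenberg inequality}

Let $m_f$ be a median of $f$ on $Q_0$, that is, a number for which $\{f>m_f\}$ and $\{f<m_f\}$ both have measure at most $1/2$. Inequalities of the following type are known with constants that depend on $n$ (cf. \cite{bds}, \cite{ler}).

\begin{theorem}
\label{rear}Let $0<s<1/2$, and let $F$ be either of the functions $(f-m_f)_\pm$. Then
\[
F^*(t)-F^*(2t)\le25\kappa_s\,(M_s^{\#}f)^*\big(t/(2\kappa_s)\big),\quad t>0 .
\]
\end{theorem}

\begin{proof}
By symmetry, take $F=(f-m_f)_+$. Let $a>(M_s^{\#}f)^*(t/(2\kappa_s))$. If $2a<\lambda<F^*(t)$, then Lemma \ref{level} gives
\[
t<|\{F>\lambda\}|\le\kappa_s|\{|F-\lambda|\le2a\}|+t/2,
\]
so that $|\{|F-\lambda|\le2a\}|>t/(2\kappa_s)$. For $\lambda=F^*(2t)+5ai$, $1\le i\le\lceil4\kappa_s\rceil$, the sets $\{|F-\lambda|\le2a\}$ are disjoint subsets of $\{F>F^*(2t)\}$, which has measure at most $2t$. So the largest of these levels is at least $F^*(t)$, and $F^*(t)\le F^*(2t)+25\kappa_sa$.
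\end{proof}

\begin{corollary}
\label{cor}(a) Inequality (\ref{JN}) holds in all dimensions with $c_1=4$ and an absolute constant $c_2>0$.

(b) $\|f^*\|_{BMO(0,1)}\preceq\|f\|_{BMO}$.

(c) If $\alpha_X>0$ and $0<s<1/2$, then $\|f-m_f\|_X\le C(X,s)\|M_s^{\#}f\|_X$, with $C(X,s)$ independent of $n$.
\end{corollary}

\begin{proof}
(a) By rescaling, we may take $Q=Q_0$. Chebyshev's inequality gives $M_{1/4}^{\#}f\le4\|f\|_{BMO}$. Thus $F^*(t)-F^*(2t)\le B:=100\kappa_{1/4}\|f\|_{BMO}$. Since $F^*(1/2)=0$, we get $F^*(2^{-k-1})\le kB$, and so
\[
|\{|f-m_f|>kB\}|\le2^{-k},\quad k=0,1,\dots
\]
As $|f_{Q_0}-m_f|\le\int|f-m_f|\le\|f\|_{BMO}\le B$, it follows that $|\{|f-f_{Q_0}|>\lambda\}|\le4\cdot2^{-\lambda/B}$.

(b) Replacing $f$ by $|f|$ at most doubles the norm, so assume that $f\ge0$. For $0\le a<b\le1$, the monotonicity of $F^*$ gives
\[
\frac1{b-a}\int_a^b\big(F^*-F^*(b)\big)\le\frac1b\int_0^b\big(F^*-F^*(b)\big)\le\sum_{k\ge1}2^{-k}kB=2B .
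\]
Hence $\|F^*\|_{BMO(0,1)}\le4B$. It remains to note that, almost everywhere,
\[
f^*(t)=m_f+\big((f-m_f)_+\big)^*(t)-\big((f-m_f)_-\big)^*(1-t).
\]

(c) Iterating Theorem \ref{rear}, we get $\|F\|_X\le25\kappa_s\sum_{k\ge0}h_X(2^{1-k}\kappa_s)\|M_s^{\#}f\|_X$. The series converges when $\alpha_X>0$.
\end{proof}

\section{The end point $s=1/2$}

We now show that Str\"omberg's end point theorem has no dimension-free form.

\begin{theorem}
\label{end}For every $R>0$ and all sufficiently large $n$ there is a bounded function $f$ on $Q_0$ such that
\[
\|M_{1/2}^{\#}f\|_{L^\infty}\le1,\qquad\int_{Q_0}\int_{Q_0}|f(x)-f(y)|\,dx\,dy\ge R .
\]
In particular, $\|M_{1/2}^{\#}f\|_X\le1$ and $\|f\|_{GaRo_X}\ge R$ for every r.i. space $X$.
\end{theorem}

The function will have opposite signs on the two sides of a hyperplane. Its modulus will vary very slowly, and will vanish on most of any cube that the hyperplane nearly bisects.

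Let $\PP_Q$ and $\EE_Q$ refer to the uniform distribution on a cube $Q\subset Q_0$. Under $\PP_Q$ the coordinates are independent. Fix a small $\eps>0$ and a continuous $1$-periodic function $\zeta$ with $0\le\zeta\le1$, $\zeta(0)=1$ and $\int_0^1\zeta=\eps^4$. Let $c_k(y)=(\lfloor ky\rfloor+\frac12)/k$, and define
\begin{align*}
Z&=n^{-1/2}\sum_i\big(x_i-\tfrac12\big)-1,&Z_k&=n^{-1/2}\sum_i\big(c_k(x_i)-\tfrac12\big)-1,\\
Y_k&=n^{-1/2}\Big|\sum_i\Big(x_i^k-\frac1{k+1}\Big)\Big|,&V_k&=\Big|\Big(\sum_i\zeta(kx_i)\Big)^{1/2}-\eps^2\sqrt n\Big| .
\end{align*}
With $\phi(z)=\log^+\big(1/\max(|z|,\eps)\big)$, put
\[
u=\phi(Z)+\sum_{k\ge1}k^{-3/2}\big(\phi(Z_k)+Y_k+V_k\big).
\]
Finally, let $t(Q)=|\PP_Q(Z>0)-\frac12|$ and $\psi(t)=\frac1{20}\log\log(1/t)$.

\begin{lemma}
\label{u}There are absolute constants $C_0$ and $t_0>0$ such that, for $\eps<t_0$ and $n\ge n(\eps)$,

(i) $\|u\|_{BMO}\le C_0$ and $u_{Q_0}\le C_0$;

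(ii) if $t:=\max(t(Q),\eps)\le t_0$, then $\PP_Q(u<\psi(t))<t/2$.
\end{lemma}

\begin{proof}
(i) It suffices to bound each of $\phi(Z)$, $\phi(Z_k)$, $Y_k$ and $V_k$ uniformly in $k$. The variance of $Y_k$ on any cube is at most $1$, and $\EE_{Q_0}Y_k\le1$. The variance of $\Sigma=\sum_i\zeta(kx_i)$ is at most its mean, so $\EE_Q(\sqrt\Sigma-\sqrt{\EE_Q\Sigma})^2\le1$. Hence
\begin{equation}
\EE_Q(V_k-a_{k,Q})^2\le1,\qquad a_{k,Q}:=\big|\sqrt{\EE_Q\Sigma}-\eps^2\sqrt n\big|, \label{V}
\end{equation}
and $a_{k,Q_0}=0$.

Let $Z'$ be $Z$ or $Z_k$, with mean $\mu$ and variance $\sigma^2\le1$ on $Q$. Then $Z'-\mu$ is a sum of independent centered variables bounded by $n^{-1/2}$, and $\phi$ is bounded and Lipschitz. Let $\mathcal N$ be a standard Gaussian variable. By Lindeberg's central limit theorem, as $n\to\infty$ with $\eps$ fixed,
\[
\EE_Q|\phi(Z')-\phi(|\mu|+\sigma)|=\EE|\phi(\mu+\sigma\mathcal N)-\phi(|\mu|+\sigma)|+o(1),
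\]
uniformly in $Q$ and $k$. The last expectation is $\preceq1$. Indeed, $\phi$ is a $1$-Lipschitz function of $\log|z|$, and for $\sigma>0$ the variable $|\mu+\sigma\mathcal N|/(|\mu|+\sigma)$ has mean at most $1$ and is less than $r$ with probability $\preceq r$. On $Q_0$ we have $\mu=-1$, so that $\phi(|\mu|+\sigma)=0$. This proves (i).

(ii) Suppose that, for a fixed $\eps$, the assertion fails for cubes $Q_n=\prod_i[y_{n,i},y_{n,i}+\ell_n]$ along a sequence $n\to\infty$. Passing to a subsequence, we may assume that
\[
\max(t(Q_n),\eps)\to t\in[\eps,t_0],\qquad\ell_n\to\ell,
\]
and that the empirical distributions of $y_{n,1},\dots,y_{n,n}$ converge weakly to a measure $\nu$. Write $\PP,\EE$ for $\PP_{Q_n},\EE_{Q_n}$, and let $\Lambda=\log(1/t)$, which is large when $t_0$ is small. We reach a contradiction by showing that, along a subsequence,
\begin{equation}
\limsup\PP(u<\psi(t)+1)\le t/4. \label{goal}
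\end{equation}

On $Q_n$ we have $Z=z_n+\ell_nW_n$, where $z_n=\EE Z$ and $\sqrt n\,W_n$ is a sum of $n$ independent variables uniform on $[-\frac12,\frac12]$. Thus $t(Q_n)=\PP(0<W_n\le|z_n|/\ell_n)$. The Gaussian limit of $W_n$ has density $\sqrt{6/\pi}>1$ at the origin. So, if $t_0$ is small, $|z_n|\le t\ell_n$ for large $n$.

Suppose first that $\ell\le\Lambda^{-3/5}$. By Hoeffding's inequality, $\PP(|W_n|>\Lambda^{1/2})\le2t^2$. Outside this event, and for large $n$, we have $|Z|\le2\Lambda^{-1/10}$, whence $u\ge\frac1{10}\log\Lambda-\log2$. This gives (\ref{goal}).

Now let $\ell>\Lambda^{-3/5}$, and let $\upsilon_\ell$ be the uniform distribution on $[0,\ell]$. The numbers $\frac1n\EE\sum_ix_i^k$ converge to the $k$-th moment of $\nu*\upsilon_\ell$. If $\nu*\upsilon_\ell\ne\upsilon_1$, then some $Y_k$ tends to infinity in probability, and (\ref{goal}) follows. So assume that $\nu*\upsilon_\ell=\upsilon_1$. Evaluating Fourier transforms at $2\pi/\ell$, we see that $k=1/\ell$ is an integer. Dividing the transforms, we see that $\nu$ is uniform on $\{0,1/k,\dots,(k-1)/k\}$. Note that $k^{-3/2}\ge\Lambda^{-9/10}$.

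Put $d_n=\ell_n-1/k$, so that $d_n\to0$. For a bounded $1/k$-periodic function $\theta$ of mean zero,
\begin{equation}
\EE\sum_i\theta(x_i)=\frac1{\ell_n}\sum_i\int_{y_{n,i}}^{y_{n,i}+d_n}\theta. \label{per}
\end{equation}
After passing to a subsequence, there are two possibilities.

If $\sqrt n|d_n|\ge\eps$ for all $n$, take $\theta(y)=\zeta(ky)-\eps^4$. Since $\zeta(ky)=1$ on the support of $\nu$, (\ref{per}) gives $\EE\Sigma-n\eps^4=nkd_n(1-\eps^4+o(1))$. Hence, for large $n$,
\[
a_{k,Q_n}=\frac{\sqrt n\,k|d_n|(1-\eps^4+o(1))}{2\eps^2}\ge\frac1{4\eps}\ge\frac1{4t}.
\]
By (\ref{V}), we have $u\ge\Lambda^{-9/10}/(8t)$ outside an event of probability at most $64t^2$. This gives (\ref{goal}).

If $\sqrt n|d_n|<\eps$ for all $n$, take $\theta(y)=c_k(y)-y$, so that $|\theta|\le1/(2k)$. For large $n$, (\ref{per}) gives $|\EE Z_k-z_n|\le\eps$, and so $|\EE Z_k|\le2t$. All but $o(n)$ of the points $y_{n,i}$ lie within $o(1)$ of $k^{-1}\mathbb{Z}$, and $\ell_n\to1/k$. Therefore
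\[
\operatorname{Var}Z_k=\frac1n\sum_i\operatorname{Var}c_k(x_i)\to0 .
\]
With probability tending to one we then have $|Z_k|\le3t$, and hence $u\ge\Lambda^{-9/10}(\Lambda-\log3)$. Again (\ref{goal}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{end}]
Let $\log^*y=0$ for $y\le1$, and $\log^*y=1+\log^*(\log y)$ for $y>1$. For $\eps$ and $n$ as in Lemma \ref{u}, define
\[
f=\sgn(Z)\,\big(\log^*\psi(\eps)-\log^*u\big)_+ .
\]
Let $Q\subset Q_0$ be a cube. If $t(Q)\le\eps$, then $f=0$ on more than half of $Q$ by Lemma \ref{u}(ii), so $\omega_{1/2}(f,Q)=0$.

Suppose that $t=t(Q)>\eps$. Let $\Omega$ be the set of points of $Q$ at which $|u-u_Q|\le2C_0/t$ and, in case $t\le t_0$, also $u\ge\psi(t)$. By Lemma \ref{u} and Chebyshev's inequality, $\PP_Q(\Omega)>1-t$. For $x,x'\in\Omega$,
\[
u(x')\le u(x)+4C_0/t\le u(x)+4C_0\big(t_0^{-1}+\exp\exp(20u(x))\big).
\]
The right side is at most a fixed iterate of the exponential function, evaluated at $u(x)$. Hence $\log^*u$ varies by at most an absolute constant on $\Omega$. One of the sets $\{Z>0\}$, $\{Z<0\}$ has probability $\frac12+t$. Its intersection with $\Omega$ occupies more than half of $Q$, and on it $f$ varies by at most an absolute constant. We conclude that $\|M_{1/2}^{\#}f\|_{L^\infty}\preceq1$.

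By the central limit theorem there is an absolute $c>0$ such that both $\{Z>0\}$ and $\{Z<0\}$ have measure at least $2c$ in $Q_0$ when $n$ is large. By Lemma \ref{u}(i), $|\{u>C_0/c\}|\le c$. Therefore
\[
\int_{Q_0}\int_{Q_0}|f(x)-f(y)|\,dx\,dy\ge c^2\big(\log^*\psi(\eps)-\log^*(C_0/c)\big).
\]
The right side tends to infinity as $\eps\to0$. Dividing $f$ by an absolute constant completes the proof.
\end{proof}

\begin{remark}
Theorem \ref{end} shows that the dimension-free constant in Theorem \ref{main} must be unbounded as $s\uparrow1/2$. Indeed, in the proof we may replace $2C_0/t$ by $4C_0/t$, and the same argument then bounds $M_s^{\#}f$ for $s\ge1/2-\eps/4$. We have not determined the true rate of growth, either in $s$ or, at the end point, in $n$.
\end{remark}

\end{document}
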